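# THE ENERGY IDENTITY AND CONTINUOUS IN TIME BUBBLING FOR THE $n$-HARMONIC MAP FLOW

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the $n$-harmonic map flow from a closed manifold of dimension $n$ into a closed manifold. For $n=2$, the energy lost at a finite singular time is known to be that of finitely many harmonic spheres. We prove the corresponding identity for every $n\ge 3$ and every target. In these dimensions it had been obtained only for a modified flow. If the target is homogeneous, for instance a round sphere, we prove more: every sequence of times approaching a singular time, or infinity, has a subsequence along which the solution splits strongly in $W^{1,n}$ into a body map and bubbles. For a general target, this holds near a finite singular time outside a very thin set of times. The proofs require no information on the singular set. They rest on a scale by scale analysis of the Moreau–Yosida approximation of the energy.

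**Contents**

1. Introduction
2. Maps with square integrable tension
3. An approximate energy
4. A criterion for bubble decomposition
5. Bubbling along the flow: proof of Theorems 1.1, 1.2 and 1.3

## 1 Introduction

### 1.1 Origin of the problem

On a manifold of dimension $n$, the integral of the $n$-th power of the gradient is conformally invariant. Its gradient flow can therefore concentrate energy at small scales, and this energy disappears at the singular time. We ask whether all of it is carried by rescaled stationary solutions.

#### 1.1.1 Mathematical formulation

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n$. Let $N\subset\mathbb R^\ell$ be a closed submanifold with second fundamental form $A$. We set
$$E(u)=\frac1n\int_M|\nabla u|^n,\qquad F(u)=|\nabla u|^{n-2}\nabla u,$$
and write $\|\cdot\|$ for the norm of $L^2(M)$. The $n$-harmonic map flow is
$$\partial_tu=\mathcal T(u):=\operatorname{div}F(u)+|\nabla u|^{n-2}A(u)(\nabla u,\nabla u).\tag{1}$$
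The field $\mathcal T(u)$ is the tension of $u$. A map with zero tension is called $n$-harmonic.

**Definition 1.1.** Let $0<T\le\infty$. A *regular solution* on $[0,T)$ is a distributional solution $u:M\times[0,T)\to N$ of (1) such that $u$ and $\nabla u$ are continuous, $\partial_tu\in L^2(M\times(0,T))$, and
$$E(u(t_2))+\int_{t_1}^{t_2}\|\partial_tu\|^2dt\le E(u(t_1))\qquad\text{for }0\le t_1\le t_2<T.$$
If $T<\infty$, then $u(t)$ converges in $L^2$ and weakly in $W^{1,n}$ as $t\to T$. We denote the limit by $u(T)$.

Hungerbühler [12] constructed a global weak solution of (1) for any initial map in $W^{1,n}(M,N)$. It has finitely many singular times and is regular between them. At each singular time, a definite amount of energy concentrates on a closed subset of $M$. Finite time singularities do occur for $n\ge3$, by Chen, Cheung, Choi and Law [3] and by Cheung and Hong [4].

#### 1.1.2 Bubbles

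**Definition 1.2.** A *bubble* is a nonconstant $C^1$ $n$-harmonic map $\omega:S^n\to N$. By stereographic projection we regard it as a map on $\mathbb R^n$ with a limit $\omega(\infty)$.

We identify each $T_aM$ with $\mathbb R^n$ through an orthonormal frame. We fix a cutoff function $\chi$ equal to $1$ near $0$ and supported below the injectivity radius of $M$.

**Definition 1.3.** A sequence $u_i\in W^{1,n}(M,N)$ has a *bubble decomposition with body* $u_*$ if there are bubbles $\omega^1,\dots,\omega^m$ ($m\ge0$), points $a_i^j\in M$ and scales $\lambda_i^j\to0$ such that
$$\frac{\lambda_i^j}{\lambda_i^k}+\frac{\lambda_i^k}{\lambda_i^j}+\frac{\operatorname{dist}(a_i^j,a_i^k)}{\lambda_i^j}\to\infty\qquad\text{for }j\ne k,\tag{2}$$
$$u_i-u_*-\sum_{j=1}^m\chi\big(\operatorname{dist}(\cdot,a_i^j)\big)\Big[\omega^j\Big(\frac{\exp_{a_i^j}^{-1}(\cdot)}{\lambda_i^j}\Big)-\omega^j(\infty)\Big]\to0\quad\text{in }W^{1,n}(M),\tag{3}$$
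and $E(u_i)\to E(u_*)+\sum_jE(\omega^j)$.

For $n\ge3$, the following results are known.

- Wang and Wei [23] proved the energy identity for sequences of regular maps with bounded energy and tension bounded in $L^2$.
- Cheung and Hong [4] obtained the energy identity and the absence of necks for global solutions of (1), along times $t_i\to\infty$ at which the tension tends to zero in $L^2$.
- Hong [11] pointed out that the loss of energy at a finite singular time is hard to control without knowing that the singular set is finite. He therefore replaced $\partial_tu$ in (1) by $(1-a+a|\nabla u|^{n-2})\partial_tu$, and proved the energy identity for this rectified flow when $0<a\le1$.

The case $a=0$, which is (1) itself, was left open in [11].

### 1.2 Main results

Our first result is the energy identity for (1).

**Theorem 1.1.** *Let $n\ge3$ and let $u$ be a regular solution on $[0,T)$ with $T<\infty$. There are finitely many bubbles $\omega^1,\dots,\omega^m$ such that*
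$$\lim_{t\to T}E(u(t))=E(u(T))+\sum_{j=1}^mE(\omega^j).$$
*More precisely, if $t_i\to T$ and $(T-t_i)\|\mathcal T(u(t_i))\|^2$ is bounded, then a subsequence of $u(t_i)$ has a bubble decomposition with body $u(T)$.*

In particular, the identity holds at every singular time of Hungerbühler's solution.

At an arbitrary time there is no useful bound on the tension. The next theorem shows that none is needed when $N$ is *homogeneous*, that is, when its isometry group acts transitively.

**Theorem 1.2.** *Let $n\ge3$, let $N$ be homogeneous and let $u$ be a regular solution on $[0,T)$ with $T\le\infty$. For every sequence $t_i\to T$, a subsequence of $u(t_i)$ has a bubble decomposition. The body is $u(T)$ if $T<\infty$, and a $C^1$ $n$-harmonic map from $M$ to $N$ if $T=\infty$.*

For a general target we have to discard a few times.

**Theorem 1.3.** *Let $n\ge3$, let $N$ be arbitrary and let $u$ be a regular solution on $[0,T)$ with $T<\infty$. There is a set of times*
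$$\mathcal X\subset\bigcup_k\big\{t:\ |t-s_k|\le h_k(T-s_k)\big\},\qquad s_k<T,\quad 0<h_k<\tfrac12,\quad \sum_k|\log h_k|^{-2}<\infty,$$
*with the following property. If $t_i\to T$ and $t_i\notin\mathcal X$, then a subsequence of $u(t_i)$ has a bubble decomposition with body $u(T)$.*

Note that $\sum_kh_k^\gamma<\infty$ for every $\gamma>0$. In particular, $\mathcal X$ has finite measure for $dt/(T-t)$. In all three theorems, when $T<\infty$ the scales satisfy $(\lambda_i^j)^n=o(T-t_i)$.

### 1.3 Comments and related results

#### 1.3.1 Ideas of the proofs

We localize the energy in scale rather than in space, by means of the Moreau–Yosida approximation
$$E_\tau(u)=\inf\Big\{E(v)+\frac{\|u-v\|^2}{2\tau}:\ v\in W^{1,n}(M,\mathbb R^\ell)\Big\}.\tag{4}$$
Heuristically, an oscillation of amplitude $\eta$ and width $r$ contributes to $E_\tau$ when $r^n\eta^{2-n}\gg\tau$.

Taking $v=u(T)$ in (4) gives
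$$E_{T-t}(u(t))\le E(u(T))+\frac12\int_t^T\|\partial_tu\|^2 .$$
This controls the large scales, however the bubbles move between $t$ and $T$. It remains to follow the increase of $E_\tau(u(t))$ as $\tau$ decreases to $0$.

For each $\tau$, we compare $u(t)$ with a slice of small tension taken in $[t-\tau,t]$. At finitely many scales this produces bubbles. Between those scales, a Liouville theorem bounds the increments of $E_\tau$ by a power $\beta$ of the comparison error.

The Pohozaev identity gives $\beta=n/(n+2)$ for any target. For homogeneous targets, the conservation laws give $\beta=1$. With this exponent, Hardy's inequality bounds the sum of all the errors by the dissipated energy, at every time.

#### 1.3.2 Open problems

i) We do not know whether the set $\mathcal X$ in Theorem 1.3 can always be taken empty.

ii) The total energy of the bubbles at a finite time does not depend on the sequence $t_i$. It would be interesting to know, for a round target sphere, whether the bubbles themselves are independent of it up to conformal transformations.

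#### 1.3.3 Comparison with the case $n=2$

For surfaces, Struwe [19] constructed the flow. The energy identity is due to Qing [16], Ding and Tian [7], and Lin and Wang [14]. The argument at a finite time uses a local energy inequality. The flux of energy through a cutoff $\zeta$ is bounded by $\int|\nabla\zeta||\nabla u|^{n-1}|\partial_tu|$, and energy and dissipation control this quantity only when $n=2$. Our proof does not use that inequality, and it gives no information on the size of the singular set.

Theorem 1.2 is a higher dimensional counterpart of the theorem of Jendrej, Lawrie and Schlag [13] for maps from $\mathbb R^2$ to $S^2$. In their setting the bubbles are classified and their energies are quantized. We use neither property. Our statements concern the $W^{1,n}$ topology. Already for $n=2$, the map $u(T)$ can be discontinuous, as Topping showed in [21].

#### 1.3.4 Related literature

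Misawa [15] reports a result on the finiteness of the singular set for the domain $\mathbb R^n$. For recent work on the elliptic energy identity, see [24]. We rely on neither paper.

Several of our tools come from elsewhere.

- The approximation (4) is classical for gradient flows [1, 2].
- The relation $\tau=r^n\eta^{2-n}$ is DiBenedetto's intrinsic scaling [6].
- The majorant $\eta$ of Section 3 is modelled on Tao's frequency envelopes [20].
- Lemmas 2.1 and 2.2 are variants of estimates in [4, 5, 12]. We prove them because we need their exact homogeneity.
- The comparison with spherical means, combined with the Pohozaev identity, goes back to Sacks and Uhlenbeck [17]. See [23] for $n\ge3$.
- The conservation laws are those of Hélein [10] and of Toro and Wang [22].

We also use two regularity theorems. A Hölder continuous weakly $n$-harmonic map is of class $C^1$ (see [9, Section 3]). A $C^1$ $n$-harmonic map of finite energy on a punctured $n$-dimensional ball extends to a $C^1$ $n$-harmonic map on the ball [8].

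For the remainder of the paper we fix an energy bound $\Lambda>0$ and take
$$\boxed{\,n\ge3,\qquad \beta=1\ \text{ if $N$ is homogeneous},\qquad \beta=\tfrac n{n+2}\ \text{ otherwise}.\,}$$
Constants $C$ depend only on $M$, $N$ and $\Lambda$, unless we say otherwise.

## 2 Maps with square integrable tension

**Definition 2.1.** A map $w\in C^1(M,N)$ is *admissible* if $E(w)\le\Lambda$ and $\mathcal T(w)\in L^2$.

**Notation 2.1.** For $u\in W^{1,n}(M,N)$, $x\in M$ and $r>0$, we set
$$\operatorname{osc}(u;x,r)=\min_{c\in\mathbb R^\ell}\Big(r^{-n}\int_{B(x,r)}|u-c|^2\Big)^{1/2},\qquad \Theta_u(r)=\max_{x\in M}\operatorname{osc}(u;x,r).$$
The function $\Theta_u$ is continuous and bounded by $C$. By Poincaré's inequality, it tends to $0$ as $r\to0$. Moreover,
$$|\operatorname{osc}(u;x,r)-\operatorname{osc}(w;x,r)|\le r^{-n/2}\|u-w\|.\tag{5}$$

We write $u^{a,\lambda}(y)=u(\exp_a(\lambda y))$. In the coordinates $y$, the metric $\lambda^{-2}g$ differs from the Euclidean one by $O(\lambda^2)$ in $C^1$ on bounded sets.

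### 2.1 Local estimates

**Lemma 2.1.** *Let $w$ be admissible and $F=F(w)$. Then $F\in W^{1,2}$. For every Lipschitz function $\zeta$,*
$$\int\zeta^2|\nabla F|^2\le C\int\zeta^2|\operatorname{div}F|^2+C\int(\zeta^2+|\nabla\zeta|^2)|F|^2.\tag{6}$$
*For every Lipschitz vector field $X$,*
$$\int\Big(F_j\cdot\nabla_kw-\frac1n|\nabla w|^ng_{jk}\Big)\nabla^jX^k=-\int\mathcal T(w)\cdot dw(X).\tag{7}$$

*Proof.* Put $p=|\nabla w|$ and $f=\operatorname{div}F\in L^2$. On the open set $\Omega=\{p>0\}$ the system is locally uniformly elliptic, so difference quotients give $w\in W^{2,2}_{loc}(\Omega)$. There we compute, in an orthonormal frame,
$$\nabla_jF_k\cdot\nabla_kF_j=p^{2n-4}\Big(|\nabla^2w|^2+2(n-2)|\nabla p|^2+(n-2)^2\frac{|dw(\nabla p)|^2}{p^2}\Big)\ge\frac{|\nabla F|^2}{(n-1)^2},$$
$$(F_k\cdot\nabla_kF_j)\nabla_jp=p^{2n-3}|\nabla p|^2+(n-2)p^{2n-5}|dw(\nabla p)|^2 .$$
Let $\varphi\in W^{1,2}\cap L^\infty$ have compact support in $\Omega$. Integrating by parts for smooth approximations of $F$, we get
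$$\int\varphi\big(\nabla_jF_k\cdot\nabla_kF_j+\operatorname{Ric}(F,F)-|f|^2\big)=\int\nabla_j\varphi\,\big(F_j\cdot f-F_k\cdot\nabla_kF_j\big).$$

We take $\varphi=\zeta^2\psi(p)$ with $\psi(p)=\min(1,\log^+(p/\epsilon))$, so that $0\le p\psi'\le1$. The terms containing $\psi'$ are at most
$$\zeta^2\psi'\big(p^{n-1}|\nabla p||f|-p^{2n-3}|\nabla p|^2\big)\le\tfrac14\zeta^2|f|^2.$$
We treat the terms containing $\nabla\zeta$ by Young's inequality and let $\epsilon\to0$. This gives (6) with the left side integrated over $\Omega$.

Since $|\nabla(\psi(p)F)|\le2|\nabla F|$ on $\Omega$, the fields $\psi(p)F$ are bounded in $W^{1,2}$. Hence $F\in W^{1,2}$. Its gradient vanishes almost everywhere on $\{F=0\}$, so (6) follows.

The tensor in (7) is a $C^1$ function of $F$, homogeneous of degree $n/(n-1)$. It therefore belongs to $W^{1,2}$. On $\Omega$, its divergence is $f\cdot\nabla w=\mathcal T(w)\cdot\nabla w$. Outside $\Omega$, both its divergence and $\nabla w$ vanish almost everywhere. This proves (7). $\square$

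**Lemma 2.2.** *There are $\epsilon_0,r_0>0$ such that the following holds. If $w$ is admissible, $r\le r_0$ and $\int_{B(x,r)}|\nabla w|^n\le\epsilon_0$, then $F=F(w)$ satisfies*
$$\int_{B(x,r/2)}\Big(|\nabla F|^2+\frac{|F|^2}{r^2}+|\nabla w|^{2n}\Big)\le C\int_{B(x,r)}|\mathcal T(w)|^2+\frac{C}{r^n}\operatorname{osc}(w;x,r)^{2n-2}.\tag{8}$$

*Proof.* We take $r_0\le1$ with $20r_0$ below the injectivity radius. Set $G(B)=\int_B(|\nabla F|^2+|\nabla w|^{2n})$.

Let $B(y,s)\subset B(x,r)$ and let $\zeta$ be a cutoff between $B(y,s/2)$ and $B(y,s)$. The inequalities of Hölder and Sobolev give
$$\int\zeta^2|\nabla w|^{2n}=\int|\nabla w|^2|\zeta F|^2\le C\epsilon_0^{2/n}\int|\nabla(\zeta F)|^2 .$$
Also $|\operatorname{div}F|\le|\mathcal T(w)|+C|\nabla w|^n$. For small $\epsilon_0$, (6) thus yields
$$G(B(y,s/2))\le C\int_{B(y,s)}|\mathcal T(w)|^2+Cs^{-2}\int_{B(y,s)}|F|^2 .$$

Next, for every $\theta>0$,
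$$s^{-2}\int_{B(y,s)}|F|^2\le\theta\int_{B(y,s)}|\nabla F|^2+C_\theta\,s^{-n}\operatorname{osc}(w;y,s)^{2n-2}.\tag{9}$$
Indeed, suppose that (9) fails. By scaling and homogeneity we find $\mathbb R^\ell$-valued maps on the unit ball, with converging metrics, such that $\|F\|_{L^2}=1$, $\nabla F$ is bounded in $L^2$ and the oscillation tends to $0$. By Rellich's theorem, a subsequence of the fields $F$ converges in $L^2$, so the gradients converge in $L^{2n-2}$. Their limit is zero because the oscillation tends to $0$. This contradicts $\|F\|_{L^2}=1$.

Denote by $H$ the right side of (8) with $C=1$. Since $\operatorname{osc}(w;y,s)^2\le(r/s)^n\operatorname{osc}(w;x,r)^2$, we have shown that
$$s^{n^2}G(B(y,s/2))\le C\theta\,s^{n^2}G(B(y,s))+C_\theta\,r^{n^2}H$$
for all such balls. For small $\theta$, Simon's absorption lemma [18, Section 2.8] removes the first term on the right and gives $G(B(x,r/2))\le CH$. The remaining term of (8) is then bounded by (9). $\square$

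We shall combine (8) with Hölder's inequality in the form
$$\int_{B(x,r)}|\nabla w|^n\le C\Big(r^{n-2}\int_{B(x,r)}|F|^2\Big)^{\frac n{2n-2}}.\tag{10}$$

**Remark 2.1.** On flat $\mathbb R^n$, (8) holds for all $r$ by scaling. Letting $r\to\infty$, we see that every bubble has energy at least $\epsilon_0/n$.

**Lemma 2.3.** *For every admissible $w$ there is a set $S=S(w)\subset M$ of at most $C$ points such that $\rho=\operatorname{dist}(\cdot,S)$ satisfies*
$$\rho(x)\le r_0\qquad\text{and}\qquad\int_{B(x,\rho(x)/2)}|\nabla w|^n\le\epsilon_0\qquad\text{for all }x\in M .$$

*Proof.* We start with a fixed finite $r_0$-net $S$. Consider the balls $B(x,s)$ with $\operatorname{dist}(x,S)\ge2s$ and $\int_{B(x,s)}|\nabla w|^n\ge\epsilon_0$. If there are any, we select one of least radius, add its centre to $S$, and repeat.

The selected radii are nondecreasing, so the selected balls are pairwise disjoint. The process therefore stops after at most $n\Lambda/\epsilon_0$ steps. $\square$

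### 2.2 Compactness

**Lemma 2.4.** *Let $w_i$ be admissible, $a_i\in M$, $\lambda_i\to0$ and $\lambda_i^n\|\mathcal T(w_i)\|^2\to0$. Along a subsequence, $w_i^{a_i,\lambda_i}$ converges weakly in $W^{1,n}_{loc}(\mathbb R^n)$ to a constant or to a bubble. The convergence is strong in $W^{1,n}_{loc}(\mathbb R^n\setminus\Sigma)$, where $\Sigma$ is the finite set of limits of the rescaled points of $S(w_i)$.*

*Proof.* The rescaled tensions tend to $0$ in $L^2$. By Lemmas 2.2 and 2.3, on compact subsets of $\mathbb R^n\setminus\Sigma$ the rescaled fields $F$ are bounded in $W^{1,2}$, and the rescaled gradients are bounded in $L^{2n}$. Along a subsequence, the gradients therefore converge there in $L^{2n-2}$.

The limit has finite energy. Outside $\Sigma$, it is locally Hölder continuous and weakly $n$-harmonic. The two regularity theorems quoted in the introduction extend it to a $C^1$ $n$-harmonic map on $S^n$. $\square$

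**Remark 2.2.** The same proof applies without rescaling. If $\|\mathcal T(w_i)\|\to0$, then every weak limit of $w_i$ is a $C^1$ $n$-harmonic map on $M$.

**Lemma 2.5.** *Suppose that $u_i\rightharpoonup u_*$ in $W^{1,n}(M,N)$ and that $u_i^{a_i^j,\lambda_i^j}\rightharpoonup\omega^j$ in $W^{1,n}_{loc}$ for $1\le j\le m$. Assume that the $\omega^j$ are bubbles, that $\lambda_i^j\to0$ and that (2) holds. Then*
$$\liminf E(u_i)\ge E(u_*)+\sum_jE(\omega^j).$$
*If $\limsup E(u_i)$ does not exceed the right side, then a subsequence has a bubble decomposition with these data.*

*Proof.* We pass to a subsequence along which the centres converge in $M$, and along which all ratios of scales and all relative positions converge or tend to infinity.

Choose a compact set $K^0\subset M$ avoiding the limits of the centres. For $j\ge1$, choose a compact set $K^j\subset\mathbb R^n$ avoiding the limits, in the $j$-th chart, of the centres of the bubbles of much smaller scale. By (2), the corresponding regions of $M$ are disjoint for large $i$. We apply lower semicontinuity in each region and then enlarge the sets $K^j$. This gives the inequality.

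In the case of equality, the $L^n$ norms of the gradients converge on each $K^j$. By uniform convexity, the gradients converge strongly there. Given $\theta>0$, choose the sets $K^j$ so that each limit map has energy less than $\theta$ outside its own set. Then $u_i$ has energy at most $(m+1)\theta+o(1)$ outside the regions. Each of the other terms in (3) has energy at most $\theta+o(1)$ outside its own region.

As $\theta$ is arbitrary, the gradient of (3) tends to $0$ in $L^n$. The expression itself is bounded and tends to $0$ in measure. $\square$

### 2.3 A Liouville theorem

Let $\Sigma\subset\mathbb R^n$ be finite. Let $f\in W^{1,n}_{loc}(\mathbb R^n\setminus\Sigma,\mathbb R^\ell)$ satisfy $\operatorname{div}F(f)=0$ outside $\Sigma$. For $a\in\Sigma$, the flux
$$q_a=\int_{\partial B(a,s)}|\nabla f|^{n-2}\partial_\nu f$$
takes the same value for almost every small $s$. We set $\Omega_j=B(0,2^j)\setminus\bigcup_{a\in\Sigma}B(a,2^{-j})$.

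**Lemma 2.6.** *There is $\delta=\delta(n)\in(0,\frac14]$ with the following property. Assume that $\int_{\Omega_j}|\nabla f|^n=O(2^{jn\delta})$, and that at each $a\in\Sigma$ one of these conditions holds:*

*i) $q_a=0$;*

*ii) $\displaystyle\int_{\partial B(a,s)}|\nabla f|^n=n\int_{\partial B(a,s)}|\nabla f|^{n-2}|\partial_\nu f|^2$ for almost every small $s$.*

*Then $f$ is constant.*

*Proof.* *First step: ii) implies i).* Let $\bar f(s)$ be the mean of $f$ on $\partial B(a,s)$, and let $b(s)^n$ be the mean of $|\nabla f|^n$ there. Then $|\bar f'|\le b$. By ii) and Hölder's inequality, $|q_a|\le n^{-1/2}|\partial B(a,s)|\,b^{n-1}$. Hence
$$|q_a\cdot\bar f'(s)|\le n^{-1/2}\int_{\partial B(a,s)}|\nabla f|^n.$$

Fix a small $s_0$, and let $\Phi_j$ be the integral of $|\nabla f|^n$ over $\{2^{-j}\le|y-a|\le s_0\}$. Let $\zeta$ be a radial cutoff equal to $1$ on this annulus and supported in $\{2^{-j-1}\le|y-a|\le2s_0\}$. We test the equation with $\zeta(f-\bar f)$ and use Poincaré's inequality on spheres. This gives
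$$(1-n^{-1/2})\Phi_j\le C_n(\Phi_{j+1}-\Phi_j)+C',$$
with $C'$ independent of $j$.

If $\Phi_j$ were unbounded, we would have $\Phi_{j+1}\ge(1+c_n)\Phi_j$ for large $j$, where $c_n>0$ depends only on $n$. The growth assumption excludes this once $2^{n\delta}<1+c_n$. So $f$ has finite energy near $a$. Since
$$|q_a|^{n/(n-1)}\le C_n\,s\int_{\partial B(a,s)}|\nabla f|^n$$
and $1/s$ is not integrable at $0$, it follows that $q_a=0$.

*Second step.* All the fluxes now vanish, and so does the flux through large spheres. For large $j$, we test the equation with $\zeta f$, where $\zeta$ is a cutoff between $\Omega_j$ and $\Omega_{j+1}$.

On each annulus of $\Omega_{j+1}\setminus\Omega_j$, the integral of $F(f)\nabla\zeta$ is zero. We may thus subtract from $f$ its mean on that annulus. Poincaré's inequality gives
$$\int_{\Omega_j}|\nabla f|^n\le C_n\int_{\Omega_{j+1}\setminus\Omega_j}|\nabla f|^n .$$
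If $f$ is not constant, the left side grows at least like $(1+1/C_n)^j$. This is impossible for small $\delta$. $\square$

This value of $\delta$ is fixed from now on.

## 3 An approximate energy

### 3.1 Definitions

Let $u\in W^{1,n}(M,N)$ be nonconstant. The quantity $E_\tau(u)$ defined in (4) is nonincreasing in $\tau$. By lower semicontinuity of $E$, it tends to $E(u)$ as $\tau\to0$. From $\|u-v\|^2\le2\|w-v\|^2+2\|u-w\|^2$ we obtain
$$E_{2\tau}(u)\le E_\tau(w)+\frac{\|u-w\|^2}{2\tau}.\tag{11}$$

**Definition 3.1.** The *defect* of $u$ at the time scale $\tau$ is
$$D_u(\tau)=\inf\Big\{\frac{\|u-w\|^2}{\tau}+\tau\|\mathcal T(w)\|^2:\ w\text{ admissible}\Big\}.$$

It satisfies
$$D_u(\sigma)\le\max(\sigma/\tau,\tau/\sigma)\,D_u(\tau).\tag{12}$$

**Definition 3.2.** With $\kappa(r,s)=\min(r/s,s/r)^\delta$, we set
$$\eta_u(r)=\max_{s>0}\kappa(r,s)\Theta_u(s),\qquad\tau_u(r)=r^n\eta_u(r)^{2-n}.$$

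We have $\Theta_u\le\eta_u\le C$ and $\eta_u(r)\ge\kappa(r,s)\eta_u(s)>0$. Consequently $\log\tau_u$ is a Lipschitz function of $\log r$, with slope between $2$ and $2n$. In particular, $\tau_u$ is an increasing bijection of $(0,\infty)$.

### 3.2 The energy above a given scale

The next lemma identifies $E_\tau(u)$, up to a small error, with the energy of a nearby admissible map outside finitely many balls. For admissible $w$, with $\rho$ as in Lemma 2.3, we define
$$\zeta_R=\min\Big(1,\big(\tfrac{\rho}{4R}-1\big)_+\Big),\qquad I(w,R)=\frac1n\int\zeta_R|\nabla w|^n .$$

**Lemma 3.1.** *Let $0<R\le r_0$, $\alpha>0$ and $\tau=R^n\alpha^{2-n}$. Let $w$ be admissible, and assume that*
$$\Theta_u(s)\le\alpha(s/R)^\delta\ \text{ for all }s\ge R,\qquad\frac{\|u-w\|^2}{\tau}+\tau\|\mathcal T(w)\|^2\le\alpha^n .$$
*Then*
$$I(w,R)-C\alpha^n\le E_{2\tau}(u)\le E_\tau(u)\le I(w,R)+C\alpha^n .$$

*Proof.* Write $F=F(w)$, $\zeta=\zeta_R$ and $I=I(w,R)$. By (5), $\Theta_w(s)\le2\alpha(s/R)^\delta$ for $s\ge R$.

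*First step: estimates away from $S(w)$.* For $j\ge0$, we cover the shell $\{4\cdot2^jR\le\rho\le8\cdot2^jR\}$ by at most $C$ balls of radius $2^jR$ centred in it. The doubled balls have bounded overlap. By Lemma 2.3, they satisfy the hypothesis of Lemma 2.2. Summing (8), we get
$$\int_{\{\rho\ge4R\}}\Big(\frac{|F|^2}{\rho^2}+|\nabla w|^{2n}\Big)\le C\|\mathcal T(w)\|^2+C\sum_{j\ge0}\frac{(2^{j\delta}\alpha)^{2n-2}}{(2^jR)^n}\le\frac{C\alpha^n}{\tau}.$$
Therefore $\|\operatorname{div}(\zeta F)\|^2\le C\alpha^n/\tau$. Moreover, (8) and (10) give $\int_B|\nabla w|^n\le C\alpha^n$ on each ball $B$ used for $j=0$.

*Second step: lower bound.* For every $v\in W^{1,n}(M,\mathbb R^\ell)$, convexity gives
$$E(v)\ge\frac1n\int\zeta|\nabla v|^n\ge I-\int\operatorname{div}(\zeta F)\cdot(v-w).$$
Hence
$$E_{4\tau}(w)\ge I-2\tau\|\operatorname{div}(\zeta F)\|^2\ge I-C\alpha^n.$$
By (11), with $u$ and $w$ exchanged, $E_{2\tau}(u)\ge I-C\alpha^n$.

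*Third step: upper bound.* Let $\tilde w$ be a mollification of $w$ at scale $R$. Since $\Theta_w(2R)\le C\alpha$, we have $|\nabla\tilde w|\le C\alpha/R$. For the same reason, on any ball $B$ of radius $R$, the map $\tilde w$ stays within $C\alpha$ of the mean of $w$ over $B$. It follows that
$$\int_B|w-\tilde w|^2\le CR^n\alpha^2=C\tau\alpha^n.$$
On the balls used for $j=0$, Poincaré's inequality and the first step also give $\int_B|w-\tilde w|^n\le CR^n\alpha^n$.

The map $v=\zeta w+(1-\zeta)\tilde w$ equals $w$ outside $\{\rho\le8R\}$, and this set is covered by $C$ balls of radius $R$. The estimates above show that
$$E(v)\le I+C\alpha^n,\qquad\|v-w\|^2\le C\tau\alpha^n .$$
Thus $E_{\tau/2}(w)\le I+C\alpha^n$, and (11) completes the proof. $\square$

### 3.3 Ranges of scales without bubbles

We now show that, where $\eta_u$ is small, it can touch $\Theta_u$ only because of the defect or of the curvature of $M$.

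**Lemma 3.2.** *There is $\epsilon_1\in(0,1)$, independent of $u$ and $r$, such that*
$$\Theta_u(r)=\eta_u(r)\le\epsilon_1\quad\Longrightarrow\quad\epsilon_1\,\eta_u(r)^n\le r+D_u(\tau_u(r))^\beta .$$

*Proof.* Suppose not. Then there are $u_i$, $x_i$ and $r_i$ such that, with $\eta_i=\eta_{u_i}(r_i)$ and $\tau_i=r_i^n\eta_i^{2-n}$,
$$\operatorname{osc}(u_i;x_i,r_i)=\eta_i\to0,\qquad r_i=o(\eta_i^n).$$
There are also admissible maps $w_i$ with
$$\tau_i^{-1}\|u_i-w_i\|^2+\tau_i\|\mathcal T(w_i)\|^2=o(\eta_i^{n/\beta}).$$

Let $c_i$ be the mean of $w_i$ on $B(x_i,r_i)$. We set
$$f_i=\frac{w_i^{x_i,r_i}-c_i}{\eta_i},\qquad H_i=\frac{r_i^n}{\eta_i^{n-1}}\,\mathcal T(w_i)^{x_i,r_i}.$$
In the rescaled metrics,
$$\operatorname{div}F(f_i)=H_i+O(\eta_i|\nabla f_i|^n),\qquad\|H_i\|_{L^2}^2=o(\eta_i^{n/\beta-n}).\tag{13}$$
By (5) and the definition of $\eta_i$, for fixed $y$ and $s$,
$$\operatorname{osc}(f_i;0,1)\to1,\qquad\limsup_i\operatorname{osc}(f_i;y,s)\le\max(s,1/s)^\delta.\tag{14}$$

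*First step: the limit.* We pass to a subsequence, and let $\Sigma$ be the set of limits of the rescaled points of $S(w_i)$. By (14), $f_i$ is bounded in $L^2_{loc}(\mathbb R^n)$.

Let $s<\frac12\operatorname{dist}(y,\Sigma)$. We apply (8) to $w_i$ and multiply by $r_i^n\eta_i^{2-2n}$. This gives
$$\limsup_i\int_{B(y,s/2)}\Big(|\nabla F(f_i)|^2+\frac{|F(f_i)|^2}{s^2}\Big)\le Cs^{-n}\max(s,1/s)^{(2n-2)\delta}.$$
Hence a subsequence of $f_i$ converges in $W^{1,2n-2}_{loc}(\mathbb R^n\setminus\Sigma)$ to a map $f$. By (13), $\operatorname{div}F(f)=0$ outside $\Sigma$. Using (10) on dyadic annuli, we also obtain $\int_{\Omega_j}|\nabla f|^n=O(2^{jn\delta})$.

The map $f$ is not constant. Indeed, suppose that $f\equiv c$. For $a\in\Sigma$ and small $s$, we then have $f_i\to c$ in $L^2(B(a,s)\setminus B(a,s/2))$. Together with (14), this gives
$$\limsup_i\int_{B(a,s)}|f_i-c|^2\le Cs^{n-2\delta}.$$
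So $f_i\to c$ in $L^2(B(0,1))$, contrary to the first part of (14).

It remains to check one of the conditions of Lemma 2.6 at each $a\in\Sigma$. Let $\zeta=\zeta(|y-a|)$ be any smooth cutoff equal to $1$ near $a$ and supported in a ball containing no other point of $\Sigma$.

*Second step: homogeneous targets.* Let $Y$ be a Killing field of $N$. Then $F(w_i)\cdot\nabla(Y(w_i))=0$, so
$$\operatorname{div}\big(F(w_i)\cdot Y(w_i)\big)=\mathcal T(w_i)\cdot Y(w_i).$$
After rescaling and testing with $\zeta$, we find
$$\Big|\int\big(F(f_i)\nabla\zeta\big)\cdot Y(w_i^{x_i,r_i})\Big|\le C_{\zeta,Y}\|H_i\|_{L^2}\to0 .$$
We may assume that $w_i^{x_i,r_i}$ converges in $L^2_{loc}$ to a point $P\in N$. In the limit, $q_a\cdot Y(P)=0$.

The derivatives of $f$ lie in $T_PN$, and hence so does $q_a$. Killing fields span $T_PN$. Therefore $q_a=0$, which is condition i).

*Third step: other targets.* Now $n/\beta=n+2$, so $\|H_i\|_{L^2}=o(\eta_i)$. We use the rescaled form of (7) with $X=\zeta\,(y-a)$. Note that $\int|\nabla f_i|^n\le C\eta_i^{-n}$.

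By Hölder's inequality, the right side of (7) is $O(\|H_i\|_{L^2}/\eta_i)=o(1)$. Replacing the metric by the Euclidean one changes the left side by $O(r_i^2\eta_i^{-n})=o(1)$. The Euclidean tensor in (7) is trace free, so only the term containing $\zeta'$ remains. In the limit,
$$\int\zeta'(|y-a|)\,|y-a|\,\Big(|\nabla f|^{n-2}|\partial_\nu f|^2-\frac1n|\nabla f|^n\Big)dy=0 .$$
Since $\zeta$ is arbitrary, this is condition ii).

In both cases, Lemma 2.6 shows that $f$ is constant, a contradiction. $\square$

The following estimate is the main step. Its right side does not grow with the number of scales between $r_1$ and $r_2$.

**Proposition 3.1.** *Let $0<r_1<r_2$. Assume that $\eta_u\le\epsilon_1$ on $[r_1,r_2]$, that $\tau_u(r_2)\le r_0^n/2$, and that $D_u\le1$ on $(0,\tau_u(r_2)]$. Then*
$$E_{\tau_u(r_1)}(u)-E_{\tau_u(r_2)}(u)\le C\Big(\max_{[r_1,r_2]}\eta_u^n+r_2+\int_0^{\tau_u(r_2)}D_u(\sigma)^\beta\,\frac{d\sigma}\sigma\Big).$$

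*Proof.* We drop $u$ from the notation, and denote the bracket by $\mathcal R$.

*First step.* We show that
$$\int_{r_1}^{r_2}\eta(r)^n\,\frac{dr}r\le C\mathcal R.\tag{15}$$
Put $h(s)=s+D(\tau(s))^\beta$. Given $r\in[r_1,r_2]$, choose $s$ with $\eta(r)=\kappa(r,s)\Theta(s)$.

If $s<r_1$, then $\eta(r)\le\kappa(r,r_1)\eta(r_1)$. Similarly, if $s>r_2$, then $\eta(r)\le\kappa(r,r_2)\eta(r_2)$.

If $s\in[r_1,r_2]$, we note that $\eta(s)\le\eta(r)/\kappa(r,s)=\Theta(s)$. So Lemma 3.2 applies at $s$. With (12), it gives
$$\eta(s)^n\le Ch(s)\le C\int_{s/2}^sh(s')\,\frac{ds'}{s'}.$$

In all cases,
$$\eta(r)^n\le\kappa(r,r_1)^n\eta(r_1)^n+\kappa(r,r_2)^n\eta(r_2)^n+C\int_0^{r_2}\kappa(r,s)^nh(s)\,\frac{ds}s .$$
We integrate against $dr/r$, using $\int_0^\infty\kappa(r,s)^n\,dr/r=2/(n\delta)$. The change of variable $\sigma=\tau(s)$ then gives (15).

*Second step.* Let $r\in[r_1,r_2]$ and $\sigma=\tau(r)$. Define $\alpha$ and $R$ by
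$$\alpha^n=\eta(r)^n+D(\sigma),\qquad R^n=\sigma\alpha^{n-2}.$$
Then $r\le R\le r_0$ and $R/r=(\alpha/\eta(r))^{(n-2)/n}$. For $s\ge R$, it follows that
$$\Theta(s)\le\eta(r)(s/r)^\delta\le\alpha(s/R)^\delta .$$
Since $D(\sigma)<\alpha^n$, some admissible map satisfies the other hypothesis of Lemma 3.1. Therefore
$$E_\sigma-E_{2\sigma}\le C\big(\eta(r)^n+D(\sigma)\big).\tag{16}$$

*Last step.* Let $\sigma_k=\tau(r_k)$. As $E_\sigma$ is nonincreasing in $\sigma$,
$$E_{\sigma_1}-E_{\sigma_2}\le(E_{\sigma_1}-E_{2\sigma_1})+\frac1{\log2}\int_{\sigma_1}^{\sigma_2}(E_\sigma-E_{2\sigma})\,\frac{d\sigma}\sigma .$$
We have $D\le D^\beta$ on $(0,\sigma_2]$, and $D(\sigma_1)\le C\mathcal R$ by (12). The result now follows from (15) and (16). $\square$

## 4 A criterion for bubble decomposition

**Theorem 4.1.** *Let $u_i,u_*\in W^{1,n}(M,N)$ with $E(u_i)\le\Lambda$. Assume that, for some positive numbers $\sigma_i\to0$,*
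$$\frac{\|u_i-u_*\|^2}{\sigma_i}\to0\qquad\text{and}\qquad\int_0^{\sigma_i}D_{u_i}(\sigma)^\beta\,\frac{d\sigma}\sigma\to0.\tag{17}$$
*Then a subsequence of $u_i$ has a bubble decomposition with body $u_*$, and $(\lambda_i^j)^n=o(\sigma_i)$.*

*Proof.* We may assume that no $u_i$ is constant. We write $\Theta_i,\eta_i,\tau_i,D_i$ for the functions attached to $u_i$. By (12) and (17), $D_i\to0$ uniformly on $(0,\sigma_i]$. Taking $v=u_*$ in (4), we get
$$E_{\sigma_i}(u_i)\le E(u_*)+o(1).\tag{18}$$

*First step: there are finitely many active scales.* Call a sequence $\lambda_i\to0$ *active* if $\liminf\Theta_i(\lambda_i)>0$. Since $\Theta_{u_*}(\lambda_i)\to0$, (5) shows that an active sequence satisfies
$$\lambda_i^n=O(\|u_i-u_*\|^2)=o(\sigma_i).$$
In particular $D_i(\lambda_i^n)\to0$. So there are admissible maps $w_i$ with
$$\lambda_i^{-n}\|u_i-w_i\|^2+\lambda_i^n\|\mathcal T(w_i)\|^2\to0.\tag{19}$$

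For any points $a_i$, the sequences $u_i^{a_i,\lambda_i}$ and $w_i^{a_i,\lambda_i}$ have the same weak limits. If $a_i$ realizes $\Theta_i(\lambda_i)$, such a limit is not constant, so it is a bubble by Lemma 2.4.

By Remark 2.1 and Lemma 2.5, there can be at most $n\Lambda/\epsilon_0$ active sequences whose mutual ratios tend to $0$ or $\infty$. After finitely many extractions, we thus have active sequences
$$\mu_i^1\ll\dots\ll\mu_i^p\qquad(p\ge0)$$
to which no further one can be added along any subsequence.

*Second step: windows and gaps.* Define $r_i^*$ by $\tau_i(r_i^*)=\sigma_i$. Then $(r_i^*)^n\le C\sigma_i\to0$.

Fix $L>1$, and call the intervals $(\mu_i^k/L,L\mu_i^k)$ *windows*. On the closure of a window, $\eta_i$ is bounded below independently of $i$. Hence $\tau_i$ is comparable there to $(\mu_i^k)^n=o(\sigma_i)$. For large $i$, the windows are therefore disjoint and contained in $(0,r_i^*)$. We call *gaps* the $p+1$ remaining intervals of $(0,r_i^*]$, and set
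$$\epsilon(L)=\limsup_i\ \sup_{\text{gaps}}\eta_i .$$

We claim that $\epsilon(L)\to0$ as $L\to\infty$. Otherwise, along a subsequence, there are $r_i\le r_i^*$ with $\eta_i(r_i)\ge c>0$ and $|\log(r_i/\mu_i^k)|\to\infty$ for every $k$. The maximum defining $\eta_i(r_i)$ is attained at some $s_i$ with $\Theta_i(s_i)\ge c$. Since $\Theta_i\le C$, the radius $s_i$ is comparable to $r_i$. It is then a new active sequence, which is impossible.

For large $L$ and large $i$, Proposition 3.1 thus applies on each gap. On the lowest gap, we let $r_1\to0$. By (17), the total decrease of $r\mapsto E_{\tau_i(r)}(u_i)$ over the gaps is at most
$$C\epsilon(L)^n+o(1).\tag{20}$$

*Third step: the decrease over a window.* Fix $k$, put $\lambda_i=\mu_i^k$ and choose $w_i$ as in (19). Along a subsequence, $S(w_i)$ splits into a fixed number of groups, of diameter $O(\lambda_i)$ and at mutual distances much larger than $\lambda_i$.

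We pick a point $a_i$ in each group and apply Lemma 2.4. Let $\mathcal B_k$ be the finite family of the nonconstant limits. They are bubbles, they do not depend on $L$, and they are also the weak limits of the corresponding rescalings of $u_i$.

For large $i$, Lemma 3.1 applies to $u_i$ and $w_i$ with $\alpha=\eta_i(R)$, both for $R=\lambda_i/L$ and for $R=L\lambda_i$. Indeed, its first hypothesis follows from the definition of $\eta_i$. Its second hypothesis follows from (19), because $\alpha$ is bounded above and below. With $\rho_i=\operatorname{dist}(\cdot,S(w_i))$, we obtain
$$E_{\tau_i(\lambda_i/L)}(u_i)-E_{\tau_i(L\lambda_i)}(u_i)\le\frac1n\int_{\{4\lambda_i/L\le\rho_i\le8L\lambda_i\}}|\nabla w_i|^n+C\epsilon(L)^n+o(1).$$
The domain of integration has one piece near each group. In the chart of that group, the piece stays in a fixed compact set on which the convergence is strong. The decrease over the window is therefore at most
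$$\sum_{\omega\in\mathcal B_k}E(\omega)+C\epsilon(L)^n+o(1).\tag{21}$$

*Last step.* The total decrease over $(0,r_i^*]$ is $E(u_i)-E_{\sigma_i}(u_i)$. We combine (18), (20) and (21), let $i\to\infty$, and then let $L\to\infty$. This gives
$$\limsup E(u_i)\le E(u_*)+\sum_{k=1}^p\sum_{\omega\in\mathcal B_k}E(\omega).$$
The centres and scales of these bubbles satisfy (2) by construction. Lemma 2.5 concludes the proof. $\square$

## 5 Bubbling along the flow: proof of Theorems 1.1, 1.2 and 1.3

### 5.1 The defect of a time slice

Let $u$ be a regular solution on $[0,T)$, and take $\Lambda\ge E(u(0))$. We put $K(t)=\|\partial_tu(t)\|$ and denote by $\nu$ the finite measure $K(t)^2dt$ on $(0,T)$. For almost every $t$, the map $u(t)$ is admissible and $\|\mathcal T(u(t))\|=K(t)$.

**Lemma 5.1.** *For every $t\in(0,T)$ and every $\sigma\in(0,t]$,*
$$D_{u(t)}(\sigma)\le2\,\nu([t-\sigma,t])\qquad\text{and}\qquad\int_0^\sigma D_{u(t)}(\tau)\,\frac{d\tau}\tau\le8\,\nu([t-\sigma,t]).$$

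*Proof.* Let $\bar K(\tau)$ be the mean of $K$ on $[t-\tau,t]$. There is $s$ in this interval such that $u(s)$ is admissible and $\|\mathcal T(u(s))\|\le\bar K(\tau)$. Also $\|u(t)-u(s)\|\le\tau\bar K(\tau)$. Hence
$$D_{u(t)}(\tau)\le2\tau\bar K(\tau)^2.$$
The first bound follows from the Cauchy–Schwarz inequality. The second follows from Hardy's inequality $\int_0^\sigma\bar K^2d\tau\le4\int_{t-\sigma}^tK^2ds$. $\square$

### 5.2 Proof of the theorems

When $T<\infty$ and $t_i\to T$, we apply Theorem 4.1 with
$$u_i=u(t_i),\qquad u_*=u(T),\qquad\sigma_i=\theta_i(T-t_i),\qquad\theta_i=\nu([t_i,T))^{1/2}+\tfrac1i\to0 .$$
Since $\|u(t_i)-u(T)\|^2\le(T-t_i)\,\nu([t_i,T))$, the first condition in (17) holds. Only the second one has to be checked.

*Proof of Theorem 1.1.* Suppose that $(T-t_i)\|\mathcal T(u_i)\|^2\le B$. Taking $w=u_i$ in Definition 3.1, we have $D_{u_i}(\sigma)\le B\sigma/(T-t_i)$. Thus
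$$\int_0^{\sigma_i}D_{u_i}(\sigma)^\beta\,\frac{d\sigma}\sigma\le\frac{(B\theta_i)^\beta}\beta\to0,$$
and Theorem 4.1 gives the decomposition.

Such sequences $t_i$ exist, because $K^2$ is integrable near $T$ and $1/(T-t)$ is not. Since $E(u(t))$ is monotone, its limit can be computed along any one of them. This proves the energy identity. $\square$

*Proof of Theorem 1.2.* Here $\beta=1$. If $T<\infty$, Lemma 5.1 bounds the integral in (17) by $8\,\nu([t_i-\sigma_i,t_i])$, which tends to $0$. So Theorem 4.1 applies.

Let $T=\infty$. Along a subsequence, $u(t_i)$ converges to some $u_*$, weakly in $W^{1,n}$ and strongly in $L^2$. We take $\sigma_i=\|u(t_i)-u_*\|+1/i$. The first condition in (17) is then clear, and the second follows from Lemma 5.1 as before. Theorem 4.1 gives the decomposition.

Finally, there are $s_i\in[t_i-1,t_i]$ with $\|\mathcal T(u(s_i))\|\to0$ and $\|u(s_i)-u(t_i)\|\to0$. By Remark 2.2, $u_*$ is a $C^1$ $n$-harmonic map. $\square$

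*Proof of Theorem 1.3.* Let $\mathcal X$ be the set of $t\in(T/2,T)$ for which there is $h\in(0,\frac16)$ with
$$\nu\big([t-h(T-t),t]\big)>|\log h|^{-2}.$$
By Vitali's covering lemma, there is a countable disjoint family of such intervals $[s_k-h'_k(T-s_k),s_k]$ whose fivefold dilations cover $\mathcal X$. Disjointness gives
$$\sum_k|\log h_k'|^{-2}\le\nu((0,T)).$$
So $\mathcal X$ has the stated form, with $h_k=3h_k'$.

Now let $t_i\to T$ with $t_i\notin\mathcal X$. For large $i$, Lemma 5.1 gives $D_{u_i}(h(T-t_i))\le2|\log h|^{-2}$ for all $h<\frac16$. Since $n\ge3$, we have $2\beta>1$. Therefore
$$\int_0^{\sigma_i}D_{u_i}(\sigma)^\beta\,\frac{d\sigma}\sigma\le2\int_0^{\theta_i}|\log h|^{-2\beta}\,\frac{dh}h\to0 ,$$
and Theorem 4.1 applies. $\square$
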